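\documentclass{article}
\usepackage{amsmath,amsfonts,latexsym,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\del}{\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cut}{\backslash\!\backslash}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\def\eproof{$\Box$ \medskip}

\begin{document}

\title{\bf The smallest limit volume of non-orientable hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The limit volumes of non-orientable hyperbolic 3-manifolds are the volumes of those that have a torus cusp. We show that such a manifold has at least the volume of the regular ideal octahedron. This is sharp and proves a conjecture of Agol. The main tool is a lower bound for volume in terms of convex cores that are bent through right angles.
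\end{abstract}

\section{Introduction}

The volumes of hyperbolic 3-manifolds form a well-ordered set whose limit points come from Dehn filling (J\o rgensen and Thurston, \cite{notes}). A cusp is either a torus or a Klein bottle. A torus can be filled in infinitely many ways and the volumes of the fillings converge to the volume of the cusped manifold, while a Klein bottle can be filled in only one way. The limit volumes of non-orientable manifolds are therefore exactly the volumes of the non-orientable manifolds with a torus cusp. For orientable manifolds the first limit volume is that of the figure-eight knot complement (\cite{CM}). The smallest cusped non-orientable manifold is the Gieseking manifold (\cite{adams}), but its cusp is a Klein bottle.

Let $V_8=3.6638\ldots$ be the volume of the regular ideal octahedron. The closest earlier result is the following.

\begin{theorem}[Agol, {\cite[Theorem 3.6]{agol}}]
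An orientable hyperbolic 3-manifold with two cusps has volume at least $V_8$.
\end{theorem}

A torus cusp lifts to two cusps of the orientation cover, so the first non-orientable limit volume is at least $V_8/2$. Agol observed that the census contains four non-orientable manifolds of volume $V_8$ with a torus cusp, and conjectured that the true value is $V_8$ (\cite[Conjecture 4.2]{agol}). We prove this conjecture.

\begin{theorem}\label{main}
Let $M$ be a non-orientable hyperbolic 3-manifold of finite volume with a torus cusp. Then
$$\vol(M)\ge V_8.$$
\end{theorem}

We do not classify the manifolds for which equality holds. Together with Agol's examples the theorem gives:

\begin{corollary}
The smallest limit point of the volumes of non-orientable hyperbolic 3-manifolds is $V_8$. For each $v<V_8$ only finitely many of these manifolds have volume at most $v$.
\end{corollary}

Agol finds an essential surface that misses a cusp, modifies it until its complement has {\em guts}, and then applies volume inequalities of Agol-Storm-Thurston and Miyamoto. When $M$ is non-orientable neither homology nor the character variety need supply such a surface. We use instead a surface at a vertex of the Thurston norm ball. Agol and Zhang \cite{AZ} showed that the non-product part of its complement carries homology, and Zhang \cite{zhang} applied this to the volumes of manifolds with three cusps. The difficulty is that this part may consist of solid tori and solid Klein bottles, in which case there are no guts. Our main estimate, Theorem \ref{corner}, gives a volume bound in this situation. It is proved by cutting a finite cover along surfaces that cross inside the solid pieces and reflecting, and it compares $M$ with a convex core bent through right angles. The estimate is sharp for a solid Klein bottle and leaves only the case of a solid torus with two sutures. There we drill out the core, and non-orientability provides a new cohomology class from which we build a surface with guts.

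\section{Guts}

Throughout, $M$ is a compact connected 3-manifold, possibly non-orientable, whose interior has a complete hyperbolic metric of finite volume. We call the components of $\del M$ its cusps. All surfaces are properly embedded and two-sided. For the standard theory of such surfaces in non-orientable manifolds see \cite{heil} and \cite[Section 3]{bonahon}.

A compact 3-manifold $X$ whose boundary consists of tori and Klein bottles is {\em admissible} if each component is $P^2$-irreducible with infinite fundamental group and incompressible boundary. We write $\vol(X)$ for the total volume of its hyperbolic pieces. Gluing admissible manifolds along boundary components gives an admissible manifold, and the volumes add.

If $S\subset X$ is a surface let $N=X\cut S$ be the result of cutting along $S$, let $\del_hN$ be the two copies of $S$ in $\del N$, and let $DN$ be the double of $N$ along $\del_hN$. The annuli and M\"obius bands into which $\del S$ cuts $\del X$ are the {\em wedges} of $S$.

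\begin{theorem}[Agol-Storm-Thurston, {\cite[Theorem 9.1]{AST}}]\label{ast}
Let $X$ be admissible and let $S\subset X$ be incompressible and boundary incompressible, with no sphere or disk components. Then $D(X\cut S)$ is admissible and
$$\vol(X)\ge \tfrac12\vol(D(X\cut S)).$$
\end{theorem}

The cited statement is for hyperbolic $X$. For the general case pass to the orientation cover, put $S$ in minimal position with the tori of the geometric decomposition, and sum over the pieces. A Seifert piece contributes zero to both sides. We will verify the hypotheses by looking at the double.

\begin{lemma}\label{converse}
Let $X$ be a compact 3-manifold whose boundary consists of tori and Klein bottles, and let $S\subset X$ have no component of positive Euler characteristic. If $D(X\cut S)$ is admissible then $X$ and $S$ satisfy the hypotheses of Theorem \ref{ast}.
\end{lemma}

{\bf Proof:} A compressing disk for $S$ doubles to a sphere. The ball that it bounds is invariant under the reflection of the double, and the fixed set in this ball is a disk. So the compression was trivial. A boundary compressing disk doubles to a disk that cuts off an invariant ball, and the same reasoning applies. An innermost disk argument now moves any sphere, projective plane or disk in $X$ off $S$, after which it is trivial. \eproof

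\begin{theorem}[Miyamoto, {\cite[Theorem 4.2]{miyamoto}}]\label{miy}
If $G$ is a hyperbolic 3-manifold of finite volume with totally geodesic boundary then $\vol(G)\ge V_8|\chi(G)|$.
\end{theorem}

A non-empty surface $S\subset M$ is {\em essential} if each component is $\pi_1$-injective and has negative Euler characteristic. It is then boundary incompressible. We say that $S$ {\em has guts} if $D(M\cut S)$ has a hyperbolic piece. The hyperbolic pieces then form the double of a manifold $G$ with non-empty geodesic boundary, and $\chi(G)$ is a negative integer whether or not $G$ is orientable. Applying the two theorems to orientation covers we get:

\begin{corollary}\label{guts}
If $M$ contains an essential surface with guts then $\vol(M)\ge V_8$.
\end{corollary}

\subsubsection*{Books}

An essential surface without guts is a {\em fibroid}. By the theory of the characteristic submanifold $N=M\cut S$ is then a {\em book}, that is, a union of pages and bindings. A {\em page} is an $I$-bundle over a surface of negative Euler characteristic. Its horizontal boundary lies in $\del_hN$ and each component of its vertical boundary lies on a binding or is a wedge. The {\em bindings} are disjoint, and each is either a collar of a cusp missed by $S$ or is {\em solid}, meaning a solid torus or a solid Klein bottle. A binding meets $\del_hN$ in $\pi_1$-injective annuli and M\"obius bands, which we call its {\em sides}.

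A solid binding is the mapping torus of a symmetry of a polygon. Every other edge of the polygon lies in $\del_hN$ and we call the remaining edges {\em prongs}. There are at least three prongs, since a piece with two is an $I$-bundle and can be absorbed into a page. At most one prong lies on $\del M$, since $N$ is a pared manifold (\cite[Lemma 3.2]{agol}).

The next lemma is due to Agol when $M$ is orientable (\cite[Theorem 3.4]{agol}) and the proof is his.

\begin{lemma}\label{cusp}
If a fibroid $S$ has a binding that meets $\del M$, and in particular if $S$ misses a cusp, then $M$ contains an essential surface with guts.
\end{lemma}

{\bf Proof:} Such a binding has a side $\sigma$ disjoint from $\del M$, and it contains a product $\sigma\times I$ joining $\sigma$ to an annulus or M\"obius band $\sigma'\subset\del M$. Replace $\sigma$ by $\del\sigma\times I$. This {\em annular compression} gives an essential surface $S'$ with the same Euler characteristic and more boundary curves, and $\sigma'$ is a wedge of $S'$. If $\sigma'$ were a vertical boundary component of a page, the disk lying over an essential arc with both ends on $\sigma'$ would compress $S$. So if $S'$ is a fibroid then $\sigma'$ lies in a binding and we can repeat the construction. An essential surface has at most $3|\chi|$ boundary curves, so we eventually reach one with guts. \eproof

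\section{Taut surfaces}

For $z\in H^1(M;\ZZ)$ let $x(z)$ be the minimum of $-\chi(S)$ over co-oriented surfaces dual to $z$ without sphere or disk components. This extends to a norm on $H^1(M;\RR)$ whose unit ball is a rational polyhedron; Thurston's proof in \cite{norm} needs only co-orientations. A surface dual to $z\neq0$ is {\em taut} if its components have negative Euler characteristic, it realizes $x(z)$, and it has as few boundary curves as possible. A taut surface is essential, it misses any cusp on which $z$ vanishes, and its boundary curves on a torus cusp are all co-oriented in the same direction.

In this section and the next all cusps of $M$, if there are any, are tori.

Let $S$ be a taut fibroid. The co-orientation divides $\del_hN$ into a bottom and a top copy of $S$. Each page is a product running from the bottom to the top, as otherwise we could lower $-\chi$ by exchanging its horizontal boundary for its vertical boundary. So top and bottom sides alternate around each binding, and a solid binding has $2k\ge4$ prongs.

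By a {\em curve} in $S$ we mean a primitive closed geodesic for a complete metric of finite area on the interior of $S$. Two curves {\em cross} if they meet transversely. The cores of the sides that are disjoint from $\del M$ give the {\em top curves} and the {\em bottom curves} of a binding, and every binding has at least one of each. The product structure on the pages gives a bijection $h$ from the curves that neither cross nor equal a bottom curve to the curves that neither cross nor equal a top curve. We say that $h(\delta)$ is a {\em successor} of $\delta$, and that each top curve of a binding is a successor of each of its bottom curves.

\begin{lemma}\label{cycle}
There is no cycle of curves in which each is a successor of the previous one.
\end{lemma}

{\bf Proof:} A cycle gives $g,t\in\pi_1(M)$, with $g$ representing one of the curves, such that $z(g)=0$, $z(t)>0$ and $t$ conjugates a power of $g$ to a power of $g$. If $g$ has an axis in hyperbolic space then $t$ preserves it, so $t$ and $g$ have a common power, which is impossible. So $g$ is parabolic and $t$ lies in the same cusp group. The cycle always passes upward through $S$, so it traces out the axis of $t$ in the tree dual to $S$. This axis is also traced out by the lifts of $S$ that meet the horosphere preserved by $g$. Hence $g$ is peripheral in $S$, a contradiction. \eproof

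The next lemma is a variant of Thurston's argument for fibered classes (\cite[Theorem 3]{norm}). See \cite{AZ} for a general statement in the orientable case.

\begin{lemma}\label{linear}
Let $S$ be a taut fibroid dual to $z$ and let $u\in H^1(M;\ZZ)$. Suppose that $S$ has no binding, or that it has a single binding which is solid and on which $u$ vanishes. Then $t\mapsto x(z+tu)$ is affine near $t=0$.
\end{lemma}

{\bf Proof:} Let $c$ be the core of the binding, if there is one. The book gives a closed 1-form $\omega$ representing $z$, with $S$ as a level set, that is non-singular on $\del M$ and on $M\smallsetminus c$. Near $c$ it is $d\operatorname{Re}(w^k)$, where $w$ is a coordinate on the polygon. Choose a generic section of $\ker\omega$ over $M\smallsetminus c$ that points outward on $\del M$ and is parallel to $c$ near $c$. Its zero set is a closed 1-manifold $\zeta$. The normal bundle of $\zeta$ is isomorphic to $\ker\omega$, so the co-orientation of $\ker\omega$ orients $\zeta$.

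Represent $u$ by a closed form $\eta$ that vanishes near $c$. For small rational $t$ the form $\omega+t\eta$ has no new singularities and its kernel is close to $\ker\omega$. A multiple of it defines a map to the circle, and by the Poincar\'e-Hopf theorem a regular level set $S_t$ satisfies $\chi(S_t)=\langle[S_t],\zeta\rangle$. No component of $S_t$ is a sphere or a disk: as we raise the level it either sweeps out a fibration of $M$ or comes close to $c$, where it contains a loop homotopic to a power of $c$. Therefore
$$x(z+tu)\le-\langle z+tu,\zeta\rangle$$
for small $t$, with equality at $t=0$. As $x$ is convex, equality holds for all small $t$. \eproof

We now reduce to the case of one binding by pushing a binding across the surface. This move appears for 2-bridge knots in \cite{HT}.

\begin{prop}\label{one}
If every taut surface dual to $z$ is a fibroid then one of them has at most one binding.
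\end{prop}

{\bf Proof:} Choose $S$ with the fewest bindings and suppose that there are at least two. Let $V$ be one of them and $U$ the union of the others. Let $S'\subset N$ be the surface that runs through the middle of the pages, above $U$ and below $V$. It is taut and it cuts $N$ into a lower book with bindings $U$ and an upper book with binding $V$. Let $h_U$ and $h_V$ be the maps of curves given by these books, so that $h=h_Vh_U$.

The manifold $M\cut S'$ is obtained from $S\times I$ by attaching $V$ to $S\times0$ along its top sides and $U$ to $S\times1$ along its bottom sides. Suppose that a top curve of $V$ crosses a bottom curve of $U$, and let $F$ be the subsurface filled by all such crossing curves. Then $F\times I$, pared along $\del F\times I$ and the attaching regions, is acylindrical. The doubles of $U$ and $V$ have incompressible boundary, since each solid binding has at least four prongs. So $S'$ has guts, contrary to hypothesis. If there are no crossings then $M\cut S'$ is a book whose bindings are obtained from $U$ and $V$ by merging along parallel sides, and by the choice of $S$ no merging occurs. Thus $S'$ also has the fewest bindings, and its map of curves is $h'=h_Uh_V$.

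Call a set of curves {\em clear} if none of them crosses or equals a bottom curve of $U$. We have shown that the top curves of $V$ are clear. To {\em saturate} a set of curves is to add all curves that are non-peripheral in the subsurface it fills. This preserves being clear. Let $\cC_0$ be the set of bottom curves of $V$. Let $\cC_{j+1}$ be the saturation of the set consisting of the top and bottom curves of $V$ and the curves $h(\delta)$, for those $\delta\in\cC_j$ where $h$ is defined.

We claim that every $\cC_j$ is clear. We argue by induction on $j$, for all choices of $S$ and $V$ at once. Let $\cC_j'$ be the corresponding sets for $S'$ and suppose that the claim holds up to $j$. Since $h_Uh=h'h_U$, and $h_U$ commutes with saturation on clear sets, we have $h_U(\cC_j)=\cC'_j$. Hence $h(\cC_j)=h_V(\cC_j')$. This set is clear because $\cC_j'$ is clear and $h_V$ takes the bottom curves of $U$ in $S'$ to those in $S$. So $\cC_{j+1}$ is clear.

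Let $\cC$ be the increasing union of the $\cC_j$ and let $\Phi$ be the subsurface that it fills. Cut $\Phi$ along the bottom curves of $V$ and discard any annuli and M\"obius bands to get a subsurface $\Phi_-$ of the pages. The top $\Phi_+$ of the product $\Phi_-\times I\subset N$ is filled by curves of $\cC$, so after an isotopy $\Phi_+\subset\Phi$. All three surfaces have the same Euler characteristic. The union of $\Phi_-\times I$ and a thin neighborhood of $\Phi$ is therefore a submanifold of $M$ bounded by tori and Klein bottles, each containing a non-trivial loop. Each of these bounds a solid torus, a solid Klein bottle or a collar of a cusp, so they cannot separate two subsurfaces of $S$ of negative Euler characteristic. It follows that $\chi(\Phi)=0$ or $\chi(\Phi)=\chi(S)$.

If $\chi(\Phi)=0$ then $\cC$ is a finite set of disjoint curves, each with a successor in $\cC$. This contradicts Lemma \ref{cycle}.

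If $\chi(\Phi)=\chi(S)$ let $\cE$ be the finite set of curves that neither cross nor equal a member of $\cC$. It contains the bottom curves of $U$. The complement of $\Phi_+$ consists of annuli and M\"obius bands, and up to isotopy it contains both $\cE$ and the top curves. So a curve $\epsilon\in\cE$ crosses no top curve. Either $\epsilon$ is a top curve of $U$, or $\epsilon=h(\delta)$ where $\delta\notin\cC$ misses $\Phi_-$ and the bottom curves of $V$, so that $\delta\in\cE$. In both cases $\epsilon$ is the successor of a member of $\cE$, and this again contradicts Lemma \ref{cycle}. \eproof

\section{Right-angled convex cores}

Let $\alpha$ and $\beta$ be systems of disjoint simple curves on a compact surface $F$. Assume that each curve in one system crosses a curve in the other and that together they fill $F$.

\begin{theorem}[Bonahon-Otal, {\cite[Th\'eor\`emes 2 and 3]{BO}}]
There is a unique hyperbolic structure of finite volume on $F\times I$ with rank one cusps along $\del F\times I$ whose boundary is totally geodesic except for right-angled corners along $\alpha\times0$ and $\beta\times1$.
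\end{theorem}

This is the convex core whose bending lamination has weight $\pi$ on $\del F$ and $\pi/2$ on $\alpha$ and $\beta$. The conditions in \cite{BO} are that the boundary of every essential annulus has positive weight and that of every essential disk has weight greater than $2\pi$, and these hold because $\alpha\cup\beta$ fills. For non-orientable $F$ we use uniqueness in the orientation cover. We denote this {\em right-angled convex core} by $Q(F)$.

The first estimate uses a two-coloring of the faces, as Atkinson does for right-angled polyhedra in \cite{atkinson}.

\begin{lemma}\label{half}
$\vol(Q(F))\ge\frac12V_8|\chi(F)|$.
\end{lemma}

{\bf Proof:} Pass to the orientation cover of $F$ and to the double covers dual to $\alpha$ and to $\beta$. The faces of $Q(F)$ can then be colored black and white so that the colors differ at each corner. The faces have total Euler characteristic $2\chi(F)$, so we may assume that the black ones contribute at most $\chi(F)$. The double of $Q(F)$ along the white faces has geodesic boundary, and its Euler characteristic is that of the black faces. Now apply Theorem \ref{miy}. \eproof

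In one case we need the exact value. A one-holed Klein bottle contains a unique two-sided simple curve, and the complement of two disjoint one-sided curves is a pair of pants. The following configuration is therefore unique up to homeomorphism.

\begin{lemma}\label{klein}
Let $F$ be a one-holed Klein bottle, $\alpha$ a pair of disjoint one-sided curves and $\beta$ the two-sided curve. Then $\vol(Q(F))=V_8$.
\end{lemma}

{\bf Proof:} Puncture $\RR^2$ at the points $(m+\frac12,n+\frac12)$ with $m+n$ even, and take the quotient by $(s,t)\mapsto(s+1,-t)$ and $(s,t)\mapsto(s,t+2)$. This is $F$, with $\alpha$ the image of the lines $t\in\ZZ$ and $\beta$ the image of the lines $s\in\ZZ$. The picture is symmetric under reflection in the lines $s\in\frac12+\ZZ$ and $t\in\frac12+\ZZ$. By uniqueness the corresponding mirrors are totally geodesic, and they cut $Q(F)$ into two copies of a right-angled polyhedron $P$ lying over $[-\frac12,\frac12]^2$. It has two ideal vertices with four faces at each, and each face at one ideal vertex is adjacent to two consecutive faces at the other.

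In the upper half space model $P$ is the region over the square $[-1,1]^2$ that lies above the four hemispheres of radius $\sqrt2$ centered at its corners. The symmetry planes of the square cut $P$ into eight orthoschemes, each with two ideal vertices and volume $\frac12\Lambda(\pi/4)$, where $\Lambda$ is the Lobachevsky function (\cite[Chapter 7]{notes}). Thus $\vol(Q(F))=8\Lambda(\pi/4)=V_8$. \eproof

\subsubsection*{Cutting along a book}

Let $S$ be a taut fibroid with a single binding $V$, which is disjoint from $\del M$. Let $\beta$ be the set of bottom curves. For each top curve $\gamma$ form the iterates $\gamma,h(\gamma),h^2(\gamma),\dots$ for as long as they are defined. No curve in the image of $h$ crosses or equals a top curve, so the iterates of all the top curves are disjoint and distinct. In particular each $\gamma$ has a last iterate $\gamma^*=h^{m_\gamma}(\gamma)$. By Lemma \ref{cycle} this is not a bottom curve, so it crosses $\beta$. Let $\alpha$ be the set of curves $\gamma^*$ and let $F_S$ be the subsurface filled by $\alpha$ and the curves of $\beta$ that it crosses.

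\begin{theorem}\label{corner}
$\vol(M)\ge\vol(Q(F_S))$.
\end{theorem}

{\bf Proof:} Let $K$ be the spine of $N$ formed by extending the middle surfaces of the pages to the core of $V$. Let $m=\max m_\gamma$ and fix $n>m+1$. The $n$-fold cyclic cover dual to $S$ contains lifts $K_1,\dots,K_n$ in ascending order, and a lift $S_0$ of $S$ between $K_n$ and $K_1$. The region between $K_j$ and $K_{j+1}$ is a copy of $S\times I$, in which the core of $K_j$ appears as the top curves in $S\times0$ and the core of $K_{j+1}$ appears as $\beta\times1$. The curves $h^i(\gamma)$ with $i<m_\gamma$ lie in the pages, so we can draw them on $K$. On $K_j$ we {\em mark} the core and those of these curves with $i\le j-2$. The marked circles cut $K_j$ into {\em sheets}.

We first find an orientable finite cover $X_0$ in which the sheets can be colored black and white with the colors alternating around every marked circle. Pass to the orientation cover. There the bindings are solid tori, and the boundary curves of sheets wrap some number $q$ of times around the cores. We build a colored cover of degree $2q$ of the preimage of $K_j$. Take $q$ black and $q$ white copies of each sheet. Over each core take two circles of degree $q$, and over each other marked circle take $2q$ circles of degree one. Color the slots for sheets around these circles alternately, using each of the two possible patterns for half of the circles. Each boundary curve of a sheet then has $q$ black and $q$ white slots, and we attach the copies accordingly. The components of $K_j$ are $\pi_1$-injective, and finitely generated subgroups of hyperbolic 3-manifold groups are separable by the work of Agol and Wise (see \cite{AFW}). So there is a finite regular cover $X_0$ in which each component of the preimage of each $K_j$ covers a component of the colored complex. We keep the same names for the preimages in $X_0$.

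We now cut $X_0$ along a sequence of $r=2n+1$ surfaces, each of which may end on the earlier ones. The first is $S_0$. Suppose that the part above level $j-1$ has been cut off, and that its lower boundary is a copy of $S$ with corners along the iterates $h^i(\gamma)$ with $i\le j-2$. Each marked circle of $K_j$, other than a core, lies directly above one of these corners. Model a neighborhood of the corner on $S^1\times\{s\ge0,\,t\ge0\}$, with the adjacent black sheet parallel to the face $s=0$ and the white sheet parallel to the face $t=0$. Let $B$ be a regular neighborhood of the cores and black sheets of $K_j$, continued in each model as the slab $1\le s\le2$. Cut along the frontier of $B$. Then cut along the part of the white sheets outside of $B$, continued in each model as $\{t=1\}\smallsetminus B$.

At a core, each sector between a black and a white sheet acquires exactly one corner. In each model the quadrant $\{s\ge2,\,t\ge1\}$ has one corner, the two strips along the old faces are each closed off by an annulus with two corners, and a copy of $S^1\times[0,1]^2$ is split off. So the part above level $j$ has corners along the iterates with $i\le j-1$ and we can continue. For $m<j<n$ the block between levels $j$ and $j+1$ covers $S\times I$ split along the non-final iterates, with corners along $\alpha\times0$ and $\beta\times1$.

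For $1\le i\le r$ let $X_i=D(X_{i-1}\cut\Sigma_i)$, where $\Sigma_i$ is the union of all copies in $X_{i-1}$ of the $i$th cutting surface. Then $X_r$ consists of $2^r$ copies of each final piece, glued by reflections in the faces. We can split the final pieces along annuli into parts of three kinds:
\begin{enumerate}
\item finite covers of right-angled convex cores;
\item products $P\times I$ with $\chi(P)\le0$, whose faces are $P\times\del I$;
\item products of $S^1$ and a polygon that has $p$ edges on the splitting annuli and $e$ corners between faces.
\end{enumerate}
In (3) the pair $(p,e)$ is $(k,0)$ with $k\ge2$ at a core, $(1,2)$ at the end of a strip or a slab, $(0,4)$ for a square, and $(2,1)$ at a corner of a block that crosses no corner on the opposite side. In each case the reflection orbifold of the polygon has Euler characteristic $1-p/2-e/4\le0$. So the copies of each part assemble to an admissible manifold, and $X_r$ is admissible.

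By Lemma \ref{converse} and downward induction, Theorem \ref{ast} applies at every stage and $\vol(X_0)\ge2^{-r}\vol(X_r)$. Counting only the covers of $Q(F_S)$ in the blocks with $m<j<n$, and dividing by the degree of $X_0$, we get
$$\vol(M)\ge\frac{n-m-1}{n}\vol(Q(F_S)).$$
The theorem follows on letting $n\to\infty$. \eproof

\begin{corollary}\label{three}
If no component of $S$ is closed and $V$ has at least three sides then $\vol(M)\ge V_8$.
\end{corollary}

{\bf Proof:} After reversing the co-orientation if necessary there are at least two top curves, so $\alpha$ has at least two components. If $\chi(F_S)\le-2$ we apply Lemma \ref{half}. Otherwise $F_S$ is connected, has boundary and has Euler characteristic $-1$. In such a surface the complement of a two-sided simple curve is a pair of pants, so all curves of $\alpha$ are one-sided. At most two sides of $V$ are M\"obius bands. Hence $\alpha$ has exactly two components and the curves of $\beta$ are two-sided. Then $F_S$ is a one-holed Klein bottle and we apply Lemma \ref{klein}. \eproof

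As a by-product we get a bound for closed manifolds, to be compared with the bound of $0.34$ obtained by Culler and Shalen \cite{CS}.

\begin{corollary}
A closed hyperbolic 3-manifold with $b_1\ge2$ has volume at least $V_8/2$.
\end{corollary}

{\bf Proof:} Take a class on the ray through a vertex of the norm ball. By Corollary \ref{guts}, Proposition \ref{one} and Lemma \ref{linear} we may assume that it is dual to a taut fibroid with exactly one binding. Apply Theorem \ref{corner} and Lemma \ref{half}. \eproof

\section{Drilling the binding}

We are left with a taut fibroid $S$, dual to a class $z$, whose only binding $V$ is disjoint from $\del M$ and has two sides. We still assume that the cusps of $M$ are tori. A solid Klein bottle with $2k$ prongs has $k+1\ge3$ sides, so $V$ is a solid torus and its sides wind $q\ge2$ times around the core $c$. Let $W$ be the complement of a thin open solid torus about $c$. Let $T$ be the new boundary torus and $\lambda$ the slope on $T$ parallel to the sides of $V$. Then $W\cut S$ is $S\times I$ with a neighborhood of a level curve removed. In other words $W$ is the complement of a curve $\gamma$ in a fiber of a surface bundle with fiber $S$.

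\begin{lemma}\label{drill}
The interior of $W$ is hyperbolic of finite volume and $S$ is taut in $W$.
\end{lemma}

{\bf Proof:} As $c$ is non-trivial in $M$, the manifold $W$ is $P^2$-irreducible. Put an incompressible torus or Klein bottle in minimal position with $S$. If it misses $S$ it is parallel to $T$. Otherwise each of its pieces is isotopic into the binding of $W\cut S$ or is vertical in a page. If some piece lies in the binding then a chain of vertical annuli joins the top curve to the bottom curve, contradicting Lemma \ref{cycle} for $M$. If all pieces are vertical then by the same lemma they lie over peripheral curves and the surface is boundary parallel. So $W$ is atoroidal. It is not Seifert fibered since $M$ is a filling of it, so it is hyperbolic by Thurston's theorem. Finally $z$ vanishes on $T$, so a taut surface in $W$ dual to $z$ is also a surface in $M$. \eproof

From now on $x$ is the norm for $W$. Let $y\in H^1(W;\ZZ)$ satisfy
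\begin{equation}\label{y}
y(\lambda)=0,\qquad y|_T\neq0,\qquad x(y+z)=x(y)+x(z).
\end{equation}
Let $Y$ be any taut surface dual to $y$ and let $N=W\cut Y$. Then $Y$ meets $T$ in $w\ge1$ curves of slope $\lambda$. We will show that one wedge can be added to $\del_hN$ without creating any new disks or annuli. The proof is an index count of the kind used in sutured manifold theory (\cite{scharlemann}). A map of an annulus into a pair $(N,R)$ is {\em essential} if it is $\pi_1$-injective and a spanning arc is not homotopic into $R$ relative to its endpoints.

\begin{lemma}\label{wedge}
There is a wedge $A\subset T$ of $Y$ such that $R=\del_hN\cup A$ satisfies:
\begin{enumerate}
\item $R$ is $\pi_1$-injective in $N$;
\item every essential map of an annulus into $(N,R)$ is homotopic to one that misses $A$.
\end{enumerate}
\end{lemma}

{\bf Proof:} We choose a second co-oriented surface $Z$. If $Y$ admits an annular compression into $T$, let $Z$ be the result of compressing a parallel copy of $Y$, so that $Z$ is disjoint from $Y$. If not, let $Z$ be the part in $W$ of the fiber containing $\gamma$, and put $Y$ and $Z$ in minimal position. In both cases $-\chi(Y)-\chi(Z)=x([Y]+[Z])$, the closed curves of $Y\cap Z$ are non-trivial, and $Z$ has a boundary curve on $T$ that is co-oriented oppositely to those of $Y$. Let $A$ be the wedge of $Y$ containing this curve.

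Let $N'=N\cut Z$. Call the components of $Y\smallsetminus Z$ and $Z\smallsetminus Y$ {\em patches}. A copy of a patch in $\del N'$ is positive if its co-orientation points into $N'$ and negative otherwise. Let $R_+$ be the union of the positive patches and those subannuli of $A\smallsetminus\del Z$ that lie between two positive patches. Define $R_-$ similarly. The arcs and circles along which the pieces of $R_\pm$ meet are {\em seams}.

We first show that $R_\pm$ is $\pi_1$-injective in $N'$. If $R_+$ is not, it has a compressing disk $\Delta$. Let $\Sigma$ be the oriented cut-and-paste sum of $Y$ and $Z$, tubed along the subannuli of $A$ in $R_+$. Then $R_+$ is $\Sigma$ cut along arcs and non-trivial circles, so $\Delta$ compresses $\Sigma$. The surface $\Sigma$ has no sphere components, its boundary curves are non-trivial, and it realizes the norm. So the component $\Theta$ containing $\del\Delta$ is a torus or a Klein bottle. If $\Theta$ were cut at all then $\del\Delta$ would be non-trivial in $W$, so $\Theta\subset R_+$.

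All patches in $\Theta$ have Euler characteristic zero, which rules out the first choice of $Z$. For the second choice, $W\cut Z$ is $S\times I$ with an annulus of $T$ in each end. As $Z$ has no annulus or M\"obius band components, $\Theta$ contains a patch $P$ of $Y$. The boundary of $P$ lies in one end of $S\times I$ and meets $Z$, so $P$ is parallel to a subsurface $P'$ of that end. If $P'$ does not contain the annulus of $T$ then an isotopy across this parallelism reduces $Y\cap Z$. If it does, then some patch of $Z$ is an annulus joining $T$ to a circle in $Y$. Since $Y$ has no annular compression into $T$, this circle is peripheral in $Y$, and again an isotopy reduces $Y\cap Z$. This contradiction proves the claim for $R_+$, and $R_-$ is the same.

Now let $g\colon(D,\del D)\to(N,R)$ be a map of a disk whose boundary is non-trivial in $R$, for (1), or a map homotopic to the given annulus, for (2). Take $g$ transverse to $Z$. Let $k$ be the number of segments of $\del D$ that map to $A$, and let $a$ and $b$ be the numbers of arcs and circles in $g^{-1}(Z)$. Choose $g$ to minimize $(k,a,b)$ lexicographically. We may assume that each segment runs straight across $A$. Since $Y$ is essential, in both cases it suffices to show that $k=0$.

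Suppose that $k\ge1$. Cut $D$ along $g^{-1}(Z)$ into regions $E$, and let $\nu(E)$ be the number of changes of sign in the sequence of patches met by $\del E$. This number is even. An endpoint of an arc on $\del_hN$ accounts for one change. A segment in $A$ that contains $j$ endpoints is divided into $j+1$ intervals, and an interval accounts for a change exactly when the curves at its ends are co-oriented in the same direction. By the choice of $A$ at least two intervals do not, so the segment accounts for at most $j-1$ changes. Hence $\sum\nu(E)\le2a-k$ and
$$\sum_E\left(\chi(E)-\tfrac12\nu(E)\right)\ge\chi(D)+a-\tfrac12(2a-k)>0.$$
So some $E$ is a disk with no change of sign. Its boundary lies in $R_+$ or $R_-$, where it is null-homotopic.

If $\del E$ crosses no seam then it is a circle of $g^{-1}(Z)$ and a homotopy reduces $b$. Otherwise some subarc of $\del E$ between consecutive seams is homotopic into a seam within its piece. If this subarc lies in $\del D$ then a homotopy reduces $k$ or $a$. If not, it is an arc of $g^{-1}(Z)$ that is homotopic into $R$, and we cut $D$ along it. For a disk, one of the two resulting disks has non-trivial boundary and smaller complexity. This proves (1). For an essential annulus the arc cuts off a disk, and by (1) discarding it changes $g$ by a homotopy and reduces the complexity. This proves (2). \eproof

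We use the wedge $A$ to close up $Y$ in $M$. The resulting surfaces are of the same kind as those found by Floyd and Hatcher in 2-bridge link complements \cite{FH}.

\begin{lemma}\label{close}
If $Y$ is a fibroid then it has a solid binding that contains a curve of slope $\lambda$ on $T$. If $Y$ has guts then $M$ contains an essential surface with guts.
\end{lemma}

{\bf Proof:} Let $A$ and $R$ be as in Lemma \ref{wedge}. If $A$ were a vertical boundary component of a page then $R$ would compress, as in Lemma \ref{cusp}. So if $Y$ is a fibroid then $A$ lies in a binding, which is solid as it contains a wedge.

Now suppose that $Y$ has guts. By (1) the double $D_RN$ of $N$ along $R$ is admissible. We claim that it has a hyperbolic piece. If not, $(N,R)$ is a union of $I$-bundles and circle fibered pieces. By (2) the core of $A$ crosses no closed curve in the horizontal boundary of an $I$-bundle. So it is isotopic to a fiber of a circle fibered piece or to a boundary curve of the horizontal boundary of an $I$-bundle. Removing such a curve from $D_RN$ creates no hyperbolic piece. But the result is $DN$, a contradiction.

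Take two parallel copies of $Y$. They cut $T$ into wedges $A=A_0,A_1,\dots,A_{2w-1}$ in cyclic order. Join the $2w$ boundary curves in pairs by $w$ nested annuli in the solid torus $M\smallsetminus W$, the first of them parallel to $A$. This gives a surface $\widehat Y\subset M$. Its class in $H^1(M;\ZZ/2)$ vanishes on $W$, hence is zero, and so $\widehat Y$ is two-sided. The annuli cut the solid torus into a collar of $A$, products joining $A_i$ to $A_{2w-i}$ for $0<i<w$, and a solid torus about $c$ attached along $A_w$. The last piece doubles to a Seifert manifold over a disk with two cone points of order $q\ge2$, which is admissible. Therefore $D(M\cut\widehat Y)$ is obtained by gluing this manifold, $D_RN$ and $Y\times S^1$ along boundary tori. It is admissible and has a hyperbolic piece. By Lemma \ref{converse} the surface $\widehat Y$ is essential, and it has guts. \eproof

We can now put the pieces together.

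\medskip
\noindent
{\bf Theorem \ref{main}}
{\em Let $M$ be a non-orientable hyperbolic 3-manifold of finite volume with a torus cusp. Then
$$\vol(M)\ge V_8.$$}

{\bf Proof:} Suppose that $\vol(M)<V_8$. By Corollary \ref{guts} and Lemma \ref{cusp} every essential surface in $M$ is a fibroid that meets every cusp, and its bindings are disjoint from $\del M$. In particular no non-zero class in $H^1(M;\ZZ)$ vanishes on a cusp.

As $M$ is non-orientable, $H_3(M,\del M;\RR)=0$ and $H_2(\del M;\RR)$ injects into $H_2(M;\RR)$. Since $\chi(M)=0$ this gives
\begin{equation}\label{betti}
b_1(M)=1+b_2(M)\ge1+\#\{\mbox{torus cusps of }M\}.
\end{equation}
A torus has first Betti number two and a Klein bottle has first Betti number one. It follows that $M$ has a single cusp, which is a torus, and that $b_1(M)=2$.

Let $z$ be an integral class on the ray through a vertex of the norm ball. By Proposition \ref{one} it is dual to a taut surface $S$ with at most one binding. By Lemma \ref{linear} there is exactly one binding and its core $c$ is non-zero in $H_1(M;\RR)$. No component of $S$ is closed, so by Corollary \ref{three} the binding has two sides.

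Form $W$ as above. It is non-orientable with two torus cusps, so $b_1(W)\ge3$ by \eqref{betti}. We can therefore choose a rational plane $\Pi\subset H^1(W;\RR)$ that contains $z$ and consists of classes that vanish on $\lambda$. A class that vanishes on $T$ extends to $M$ and vanishes on $c$, so it is a multiple of $z$. The norm ball of $W$ meets $\Pi$ in a polygon. Choose an edge that meets the ray through $z$, and let $y$ be an integral class on the ray through an endpoint of this edge, with $y$ not a multiple of $z$. Then $y$ satisfies \eqref{y} and $x|_\Pi$ is not affine near $y$.

By Lemma \ref{close} every taut surface dual to $y$ is a fibroid, so by Proposition \ref{one} one of them has at most one binding. By Lemma \ref{close} again it has a solid binding containing a curve of slope $\lambda$, and every class in $\Pi$ vanishes on this binding. Lemma \ref{linear} now shows that $x|_\Pi$ is affine near $y$, a contradiction. \eproof

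\end{document}
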